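\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fy}{\varphi}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\Lb}{\underline{L}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[The final state of Bianchi IX vacuum spacetimes]{The final state of large solutions of the five-dimensional vacuum Einstein equations with Bianchi IX symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider asymptotically flat vacuum spacetimes in $4+1$ dimensions with triaxial Bianchi IX symmetry. We prove that every solution with a complete future null infinity decouples into radiation and a Schwarzschild--Tangherlini exterior whose mass is the final Bondi mass. If this mass is zero, the limit is Minkowski space. Otherwise the convergence holds up to the horizon, and the Penrose inequality is saturated in the limit. No smallness is assumed. This establishes the final state conjecture in this symmetry class, conditional only on the completeness of null infinity, which is known for data containing a trapped surface.
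\end{abstract}

\maketitle

\section{Introduction}

The final state conjecture is the counterpart of soliton resolution for the Einstein vacuum equations. It predicts that an asymptotically flat solution without naked singularities decouples into stationary black holes and gravitational radiation. In $3+1$ dimensions it has no spherically symmetric test case, because of Birkhoff's theorem. Bizo\'n, Chmaj and Schmidt \cite{BCS1,BCS2} observed that in $4+1$ dimensions the vacuum equations do have a dynamical, asymptotically flat reduction to $1+1$ dimensions. One takes
\begin{equation}\label{ansatz}
g=g_2+\frac{r^2}{4}\sum_{i=1}^3e^{2B_i}\vartheta_i^2,\qquad B_1+B_2+B_3=0,
\end{equation}
where the $\vartheta_i$ are the standard left-invariant forms on $SU(2)\simeq\mathbb S^3$, and $r,B_i$ are functions on a Lorentzian surface with metric $g_2$. This is called \emph{triaxial Bianchi IX} symmetry. The case $B_1=B_2$ is called \emph{biaxial}.

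We regard $\fy:=B/\sqrt3$ as a function with values in a Euclidean plane, and put
\[
P(\fy):=\frac13\sum_{i=1}^3\big(2e^{-2B_i}-e^{4B_i}\big),\qquad V:=1-P,\qquad N:=g(\nabla r,\nabla r)=1-\frac{\mu}{r^2}.
\]
The scalar curvature of an orbit is $6P/r^2$, and $\mu$ is a multiple of its Hawking mass. In Bondi coordinates we have
\[
g_2=-\s^2N\,du^2-2\s\,du\,dr,\qquad k:=\s N,
\]
and the vacuum equations give
\begin{equation}\label{bondi}
\nabla^a(r^3\nabla_a\fy)=r\nabla V(\fy),\qquad \s_r=r|\fy_r|^2\s,\qquad \mu_r=2rV+r^3N|\fy_r|^2 .
\end{equation}
The Schwarzschild--Tangherlini metric is the solution with $\fy=0$, $\s=1$ and $\mu$ constant. Its horizon is at $r=\sqrt\mu$. The integral curves of $\Lb:=2\p_u-k\p_r$ are the ingoing null rays. We write $C_v$ for the ray that starts at $(u,r)=(0,v)$.

By an \emph{outer region with complete null infinity} we mean a smooth vacuum metric \eqref{ansatz} on $\D=\{0\le u<\infty,\ r\ge r_0(u),\ r>0\}$ with the following properties.
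\begin{itemize}
\item[(H1)] The function $r_0\geq0$ is continuous and nonincreasing, and $r=r_0(u)$ is an ingoing null ray for as long as $r_0>0$.
\item[(H2)] We have $0\le\mu<r^2$ and $\s>0$, and $\s\to1$ as $r\to\infty$ for each $u$.
\item[(H3)] On the initial cone, $|\p_r(r^{3/2}\fy)(0,r)|\le C/r$ for large $r$.
\end{itemize}
Thus the inner boundary is an ingoing ray, a center, or the former followed by the latter. By (H2) the region contains no trapped or anti-trapped orbits and $u$ is Bondi time. We only need $u$ to be a $C^1$ function of a smooth retarded time. Completeness is expressed by the fact that $u$ ranges over all of $[0,\infty)$.

The numerical work in \cite{BCS1,BCS2} indicates that generic solutions either disperse or settle down to a Schwarzschild--Tangherlini black hole. Dafermos and Holzegel \cite{DH} proved that a trapped orbit implies the completeness of null infinity and the Penrose inequality on the event horizon, and they deduced orbital stability of the black hole. Holzegel \cite{Ho} proved asymptotic stability, with decay rates, under small biaxial perturbations. To our knowledge, convergence was not known for large data, even in the biaxial case, nor for small triaxial data.

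Convergence for large data is known for the spherically symmetric massless scalar field, by Christodoulou \cite{C87} and Dafermos and Rodnianski \cite{DR1}; see \cite{AKU} for a recent account. These works use monotonicity that depends on the absence of a potential for the field. Here $V$ is unbounded and $P$ changes sign, so there is not even an a priori red-shift. In vacuum, the convergence results we know of are perturbative, such as the recent preprint \cite{Hi} on Kerr, or concern the Robinson--Trautman metrics \cite{Ch}, which obey a parabolic equation. We prove the following.

\begin{thm}[Classification of solutions with complete null infinity]\label{main}
Consider an outer region with complete null infinity. The Bondi mass $\mu_B(u):=\lim_{r\to\infty}\mu$ and the radiation field $F(u):=\lim_{r\to\infty}r^{3/2}\Lb\fy$ exist, and
\begin{equation}\label{balance}
\mu_f:=\lim_{u\to\infty}\mu_B(u)=\mu_B(0)-\frac12\int_0^\infty|F|^2\,du .
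\end{equation}
Set $r_f:=\sqrt{\mu_f}$. For every $\de>0$,
\begin{equation}\label{ext}
\sup_{r\ge r_f+\de}\big(|\fy|+|\fy_r|+|\s-1|+|\mu-\mu_f|\big)(u,r)\to0\quad\text{as }u\to\infty .
\end{equation}
Along the ingoing rays there is a decomposition
\begin{equation}\label{dec}
\s^{-1/2}r^{3/2}\Lb\fy\big|_{C_v}=F+\epsilon_v,\qquad \|\epsilon_v\|^2_{L^2(0,\infty)}+\int_{C_v}rkV\,du\to0\quad\text{as }v\to\infty,
\end{equation}
where the left-hand side is extended by zero if $C_v$ ends at the center. Exactly one of the following occurs.
\begin{itemize}
\item[(1)] \textbf{Dispersion:} $\mu_f=0$. All of the mass is radiated, and the limit in \eqref{ext} is Minkowski space.
\item[(2)] \textbf{Black hole:} $\mu_f>0$. For large $v$ the ray $C_v$ exists for all $u$. The limits $r_H(v)$ and $\mu_H(v)$ of $r$ and $\mu$ along it satisfy
\begin{equation}\label{hor}
r_H(v)\to r_f,\qquad\mu_H(v)\to\mu_f,\qquad\sup_{C_v}|\fy|\to0\quad\text{as }v\to\infty .
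\end{equation}
\end{itemize}
\end{thm}

We combine this with the main theorem of \cite{DH}, which reads as follows. Suppose that asymptotically flat triaxial data contain a trapped or marginally trapped orbit, and that no orbit between it and the end is anti-trapped or marginally anti-trapped. Then the exterior of the maximal development is bounded by an event horizon that is regular up to timelike infinity, null infinity is complete, and $r\le r_f$ on the horizon.

\begin{cor}\label{trapped}
Suppose in addition that such data are Schwarzschild--Tangherlini near infinity. Then the exterior converges, in the sense of \eqref{ext}--\eqref{hor}, to the Schwarzschild--Tangherlini black hole of radius $r_f>0$. In particular the event horizon becomes round and its radius tends to $r_f$.
\end{cor}

\begin{rem}
The proof adapts the strategy of C\^ote, Kenig, Lawrie and Schlag \cite{CKLS} for equivariant wave maps. They remove the energy from the self-similar region and extract the radiation. They then use an exterior energy estimate \cite{CKS} to show that a nonzero remainder would have to radiate as well. Here the last step takes the form of a rigidity statement, Proposition~\ref{rigid}: a limit of time translates does not radiate, and is therefore static. As in \cite{CKLS}, the underlying free wave lives in an even dimension, now $8$. The new features are that the light cones depend on the solution, that there are non-radiating static tails $\fy\sim r^{-4}$, and that mass might hover near $r=r_f$ forever.
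\end{rem}

\begin{rem}
The principle that non-radiating solutions are static goes back to \cite{DKM,KLS} for semilinear waves; see \cite{AS} for time-periodic vacuum spacetimes. The statement \eqref{ext} is modeled on \cite{C87}. Proposition~\ref{far} uses the $r^p$ multipliers of \cite{DR2}, Lemma~\ref{decay} is a scaling argument in the manner of \cite{Si}, and Lemma~\ref{nohair} starts from the identity of \cite{Be}. Lemma~\ref{shell} is close in spirit to the trapped surface criterion of \cite{C91} and to the relation for crossing null shells in \cite{DtH}.
\end{rem}

\begin{rem}\label{compl}
Our completeness hypothesis follows from that of Christodoulou \cite{C99}. Indeed, $r$ is concave in the affine parameter $s$ of an ingoing ray, and $k\le1$. If $u$ ranged only over $[0,u_+)$, every ray with $dr/ds=-1$ at $u=0$ would have affine length at most $u_+/2$. We do not prove that completeness is generic, which is weak cosmic censorship. We also obtain no rates, and in case (1) we do not describe the region $r=o(1)$.
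\end{rem}

\section{Preliminaries}

Throughout, $\psi:=r^{3/2}\fy$, $\theta:=\p_r\psi$ and $q:=35/4$. Constants may depend on the solution.

Let $x$ be a decreasing function of $u$ and $y$ an increasing function of the label $v$ of the ingoing rays. Then $g_2=2\om\,dx\,dy$, with $r_x,r_y>0$ and $N=2r_xr_y/\om$. Up to normalization, the vacuum equations are those of \cite{DH}:
\begin{gather}
(r_x/\om)_x=-r|\fy_x|^2/\om,\qquad (r_y/\om)_y=-r|\fy_y|^2/\om,\label{ray}\\
(r^3)_{xy}=3\om rP,\qquad \psi_{xy}=\tfrac12\om r^{-1/2}\big((3P-\tfrac94N)\fy+\nabla V\big),\label{wave}\\
(\log\om)_{xy}=3\om(N-P)/r^2-3\fy_x\cdot\fy_y .\label{om}
\end{gather}
They imply
\begin{equation}\label{mass}
\mu_x=2rVr_x+2r^3r_y|\fy_x|^2/\om,\qquad \mu_y=2rVr_y+2r^3r_x|\fy_y|^2/\om .
\end{equation}
In Bondi coordinates we obtain, besides \eqref{bondi}, the identity $k_r=2\s(P-N)/r$ and
\begin{gather}
2\theta_u-\p_r(k\theta)=-G,\qquad G:=\s r^{-1/2}\big((3P-\tfrac94N)\fy+\nabla V\big),\label{theta}\\
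\Lb\mu=-2rkV-\frac{r^3}{\s}|\Lb\fy|^2,\qquad \mu_u=-\frac{2r^3}{\s}\big(|\fy_u|^2-k\,\fy_u\cdot\fy_r\big).\label{muu}
\end{gather}
Along an ingoing ray parametrized by $r$, equation \eqref{theta} reads
\begin{equation}\label{H}
\frac{d\theta}{dr}=\frac{G-k_r\theta}{k}=:H(r,\psi,\theta,\mu).
\end{equation}
The factor $\s$ cancels in this quotient, and $H$ is smooth where $r>0$ and $\mu<r^2$.

\begin{lem}\label{pot}
We have $\fy\cdot\nabla V\ge0$, $V\ge0$, and $\nabla V=8\fy+O(|\fy|^2)$ near $\fy=0$.
\end{lem}

\begin{proof}
Let $a_i=e^{2B_i}$. The gradient of $V$ with respect to $B$, in the plane $\sum B_i=0$, has components
\[
s_i=\tfrac49\big(2a_i^2-a_i(a_j+a_l)-(a_j-a_l)^2\big),\qquad\{i,j,l\}=\{1,2,3\}.
\]
This gives the expansion at $0$. Suppose that $a_1\ge a_2\ge a_3$. Then clearly $s_3\le0$. Also $s_1\ge0$, since $2a_1^2-a_1(a_2+a_3)\ge a_1(a_2-a_3)\ge(a_2-a_3)^2$. As $\sum s_i=0$, we get $\sum B_is_i=(B_1-B_2)s_1+(B_3-B_2)s_3\ge0$. Integrating from $V(0)=0$ gives $V\geq0$.
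\end{proof}

Hence $\mu$ increases along outgoing rays and decreases along ingoing ones. By \eqref{bondi} and (H2) we have $k\le\s\le1$. So every point of $\D$ lies on some $C_v$, and
\begin{equation}\label{late}
r\ge v-u/2\quad\text{on }C_v .
\end{equation}
A ray can end only at $r=0$. By (H3), $|\psi(0,r)|\lesssim\log r$ for large $r$, so $\mu$ is bounded on the initial cone. Therefore $0\le\mu\le M$ on $\D$ for some constant $M$.

\subsection{Properties of solutions near null infinity}

We first show that no energy lingers at large radii.

\begin{prop}\label{far}
There is $R>r_0(0)$ such that for $u\ge0$ and $r\ge R$ we have $k\ge\frac12$ and
\begin{gather}
|\s-1|+|k-1|+r|k_r|\lesssim r^{-2},\qquad G=q\psi/r^2+O(r^{-3}|\psi|),\label{coef}\\
|\psi|\lesssim r^{3/8},\qquad|\theta|\lesssim r^{-5/8},\qquad0\le\mu_B(u)-\mu(u,r)\lesssim r^{-1/4}.\label{tight}
\end{gather}
\end{prop}

\begin{proof}
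Take $R^2\ge2M$, so that $N\ge\frac12$ for $r\ge R$. By \eqref{mass} we have $\int r^3|d\fy/dr|^2\,dr\le2M$ along the part of any ingoing or outgoing ray in $r\ge R$. On ingoing rays, Cauchy--Schwarz and (H3) then give $|\fy|\lesssim1/r$. On outgoing rays we get $0\le-\log\s\le2M/r^2$. With Lemma~\ref{pot} this proves \eqref{coef}, and $k\ge\frac12$ after we increase $R$. Gronwall's inequality for \eqref{H} now yields
\begin{equation}\label{transport}
|\theta(u,r)|\lesssim v^{-1}+\int_r^v|\psi|\,s^{-2}\,ds ,
\end{equation}
where the integral is taken along the ray $C_v$ through $(u,r)$. Since $|\psi|\lesssim r^{1/2}$, we find $|\theta|\lesssim r^{-1/2}$.

Taking the inner product of \eqref{theta} with $\theta$ and using these bounds, we obtain
\[
\p_u|\theta|^2=\tfrac12\p_r\big(k|\theta|^2\big)-\frac{q}{2r^2}\p_r|\psi|^2+O(r^{-3}).
\]
Fix $u_1>0$ and multiply by
\[
f(u,r):=r^{3/2}\big(r+\tfrac1{20}(u_1-u)\big)^{-5/4},\qquad0\le u\le u_1 .
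\]
We have $f_r\ge f/(4r)$ and $f_u\le f/(16r)$, so that $f_u\le\frac12kf_r$. Also $(f/r^2)_r\le0$ and $\int_0^{u_1}f\,du\lesssim r^{5/4}$. We integrate over $[0,u_1]\times[R,\infty)$. Both bulk terms have a favorable sign, and the boundary term at infinity vanishes because $f\le r^{1/4}$. Thus
\[
\int_R^\infty r^{1/4}|\theta(u_1,r)|^2dr\lesssim\int_R^\infty r^{1/4}|\theta(0,r)|^2dr+R^{5/4}+\int_R^\infty r^{5/4-3}dr\lesssim1,
\]
uniformly in $u_1$. By Cauchy--Schwarz $|\psi|\lesssim r^{3/8}$, and then \eqref{transport} gives $|\theta|\lesssim r^{-5/8}$. It follows that $\mu_r\lesssim r^{-5/4}$, which proves the last bound.
\end{proof}

\begin{cor}[Extraction of the radiation term]\label{rad}
The field $F$ exists and is continuous, and \eqref{balance} holds. For $r\ge R$,
\begin{equation}\label{psiu}
2\psi_u=F+k\theta+\int_r^\infty G\,ds,\qquad r^{3/2}\Lb\fy=F+O(r^{-5/8}).
\end{equation}
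\end{cor}

\begin{proof}
By \eqref{theta}, $\p_r(2\psi_u-k\theta)=-G=O(r^{-13/8})$. Also $r^{3/2}\Lb\fy=2\psi_u-k\theta+\frac32k\psi/r$. This proves \eqref{psiu}. By \eqref{muu}, $\mu_u\to-\frac12|F|^2$ as $r\to\infty$, locally uniformly in $u$. Since $\mu_B\geq 0$, this gives \eqref{balance}.
\end{proof}

The next lemma compares the solution with its time translates without loss of derivatives.

\begin{lem}\label{tworays}
Let $u(s),\tilde u(s)$, $R\le r\le s\le\rho$, be two ingoing rays parametrized by the radius. Let $[h](s)$ denote the difference of the values of a function $h$ on them at radius $s$. Then
\begin{gather}
|u(s)-\tilde u(s)|\le(1+Cr^{-2})|u(r)-\tilde u(r)|,\label{sep}\\
|[\theta](r)|\le\Big(1+\frac Cr\Big)\Big(|[\theta](\rho)|+\int_r^\rho\Big(\frac{q}{s^2}|[\psi]|+\frac{C}{s^3}|[\mu]|\Big)ds\Big).\label{dtheta}
\end{gather}
\end{lem}

\begin{proof}
The rays solve $dr/du=-k/2$. Since $k_r=O(r^{-3})$, the difference of their radii at equal values of $u$ changes by a factor $1+O(r^{-2})$. Since $k=1+O(r^{-2})$, this is equivalent to \eqref{sep}. On the convex set defined by the bounds on $\psi,\theta$ in \eqref{tight} and by $0\le\mu\le M$, we have
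\[
\p_\psi H=qr^{-2}\,\mathrm{Id}+O(r^{-3}),\qquad|\p_\theta H|+|\p_\mu H|\lesssim r^{-3}.
\]
So \eqref{dtheta} follows from \eqref{H} and Gronwall's inequality.
\end{proof}

\section{Asymptotics of solutions with complete null infinity}

We now prove Theorem~\ref{main}, starting with the region away from the horizon.

\begin{prop}\label{exterior}
We have $\lim_{u\to\infty}r_0(u)\le r_f$, and \eqref{ext} holds.
\end{prop}

We first show that limits of time translates are static for large $r$. We then continue them inward and identify them. In the last subsection we treat the region near $r=r_f$. We write $Z:=(\psi,\theta,\s,\mu)$.

\subsection{The static solution at $u=+\infty$}

\begin{lem}\label{compact}
Let $u_n\to\infty$. Along a subsequence, $Z(u_n+\cdot,\cdot)$ converges locally uniformly on $\R\times[R,\infty)$ to some $Z^\infty$. The limit satisfies \eqref{coef} and \eqref{tight} with $\mu_B\equiv\mu_f$, the equations for $\psi_r,\s_r,\mu_r,\mu_u$, equation \eqref{H} along its own ingoing rays, and the first identity in \eqref{psiu} with $F=0$.
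\end{lem}

\begin{proof}
By \eqref{psiu} and \eqref{muu}, $|\psi_u|\lesssim1+|F|$ and $|\mu_u|\lesssim1+|F|^2$, where $F\in L^2$. So the translates of $\psi$ and $\mu$ are equicontinuous in $u$, and they are uniformly Lipschitz in $r$. In \eqref{dtheta} we have $|[\theta](\rho)|\lesssim\rho^{-5/8}$, which is small for large $\rho$. Hence Lemma~\ref{tworays} shows that the translates of $\theta$ are equicontinuous in $u$. They are uniformly Lipschitz along ingoing rays, so they are jointly equicontinuous.

We apply Arzel\`a--Ascoli. The convergence of $\s=\exp(-\int_r^\infty s|\fy_s|^2ds)$ follows from \eqref{tight}. The ingoing rays converge because $k$ is uniformly Lipschitz in $r$. Finally $F(u_n+\cdot)\to0$ in $L^2_{\rm loc}$, so $\psi_u$ converges in $L^2_{\rm loc}(du)$ for each $r$. We can therefore pass to the limit in the integrated equations.
\end{proof}

\begin{prop}\label{rigid}
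There is $R_1\ge R$ such that $Z^\infty$ is independent of $u$ for $r\ge R_1$.
\end{prop}

In the rest of this subsection we drop the superscript $\infty$. Lemma~\ref{tworays} remains valid for the limit, with the same proof. We begin with the linear problem.

\begin{lem}\label{linear}
Let $W\in C^1(\R\times(0,\infty))$ satisfy $|W|\lesssim\max(r^{-2},r^{1/2})$ and
\begin{equation}\label{lin}
W_r=-q\int_r^\infty W\big(u-2(s-r),s\big)\frac{ds}{s^2},\qquad2W_u-W_r=q\int_r^\infty W(u,s)\frac{ds}{s^2}.
\end{equation}
Then $W=0$.
\end{lem}

\begin{proof}
Fix $r_1>0$ and $h\in\R$, and let $D_hW=W(u+h,r)-W(u,r)$. Suppose that a solution of \eqref{lin} is $O(r^{-\gamma})$ on $r\ge r_1$, uniformly in $u$, with $\gamma>-1$. Then its $u$-derivative is $O(r^{-\gamma-1})$. So its difference is again a solution and is $O(r^{-\gamma-1})$. It follows that
\[
A:=\sup_{u\in\R,\ r\ge r_1}r^{7/2}|D_h^4W|<\infty .
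\]
Integrating the first equation in \eqref{lin} from infinity gives $A\le q\cdot\frac29\cdot\frac27A=\frac59A$. Hence $A=0$.

A bounded sequence with vanishing fourth differences is constant. As $h$ and $r_1$ are arbitrary, $W$ is independent of $u$. Then $W''=qW/r^2$, so $W=c_1r^{-5/2}+c_2r^{7/2}$. The assumed bound forces $c_1=c_2=0$.
\end{proof}

\begin{lem}\label{decay}
The limit satisfies $|\psi|\lesssim r^{-2}$ and $|\theta|+|\psi_u|\lesssim r^{-3}$, uniformly in $u$.
\end{lem}

\begin{proof}
Let $\Psi(r):=\int_r^\infty\sup_u|\psi(u,s)|\,s^{-2}ds$. We integrate \eqref{H} from infinity, where $\theta$ vanishes, and we use \eqref{psiu} with $F=0$. By \eqref{coef}, this gives $|\theta|+|\psi_u|\lesssim\Psi$ and
\begin{equation}\label{approx}
\theta=-q\int_r^\infty\psi(u(s),s)\frac{ds}{s^2}+O\Big(\frac\Psi r\Big),\qquad2\psi_u-\theta=q\int_r^\infty\psi(u,s)\frac{ds}{s^2}+O\Big(\frac\Psi r\Big).
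\end{equation}
Here $u(s)=u-2(s-r)+O(1/r)$ is the ingoing ray through $(u,r)$. In particular, it suffices to prove the bound on $\psi$.

Let $w_\la(r):=r^2(1+r/\la)^{-5/2}$ and $S_\la:=\sup w_\la|\psi|$. This is finite by \eqref{tight}, and we must show that it stays bounded as $\la\to\infty$. If it does not, there are $\la_n$ and points $(t_n,r_n)$ with
\[
w_{\la_n}(r_n)|\psi(t_n,r_n)|\ge\tfrac12S_{\la_n}\to\infty .
\]
Necessarily $r_n\to\infty$. Set $W_n(u,r):=\psi(t_n+r_nu,r_nr)/|\psi(t_n,r_n)|$. Since $-\frac12\le rw_\la'/w_\la\le2$, we have
\[
|W_n|\le2\max(r^{-2},r^{1/2})\quad\text{for }r\ge R/r_n .
\]
The bound $|\theta|+|\psi_u|\lesssim\Psi$ shows that the $W_n$ are locally uniformly Lipschitz. A subsequence converges to a function $W$ with $|W(0,1)|=1$. By \eqref{approx} and dominated convergence, $W$ is a $C^1$ solution of \eqref{lin}. This contradicts Lemma~\ref{linear}.
\end{proof}

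\begin{proof}[Proof of Proposition~\ref{rigid}]
Let $X:=\sup_{u\in\R,\,r\ge R_1}r^3|\psi_u|$, which is finite by Lemma~\ref{decay}. By \eqref{muu} we have $|\mu_u|\lesssim|\psi_u|$. Consider the ingoing rays through $(u,r)$ and $(\tilde u,r)$, where $r\ge R_1$. By \eqref{sep},
\[
|[\psi](s)|\le(1+Cr^{-2})Xs^{-3}|u-\tilde u|,\qquad|[\mu](s)|\le CXs^{-3}|u-\tilde u| .
\]
We insert this in \eqref{dtheta} and let $\rho\to\infty$, to get
\[
|\theta(u,r)-\theta(\tilde u,r)|\le\Big(1+\frac C{R_1}\Big)\frac q4Xr^{-4}|u-\tilde u|,
\]
with $C$ independent of $R_1$. Since $\psi$ vanishes at infinity, integration in $r$ gives $X\le(1+C/R_1)\frac q{12}X$. But $q/12=35/48<1$, so $X=0$ for large $R_1$. Thus $\psi$ is independent of $u$ for $r\ge R_1$, and hence so are $\theta$, $\s$ and $\mu$.
\end{proof}

\subsection{Identification of the limit}

For $r\ge R_1$ the function $Z^\infty(r)$ solves the ordinary differential system formed by $\psi'=\theta$, by \eqref{H}, and by the equations for $\s_r$ and $\mu_r$. Let $Z_*$ be its maximal continuation within the set $\{r>0,\ \s>0,\ \mu<r^2\}$, and let $(r_*,\infty)$ be its interval of existence.

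\begin{lem}\label{inward}
We have $\lim_{u\to\infty}r_0(u)\le r_*$, and $Z(u_n,\cdot)\to Z_*$ locally uniformly on $(r_*,\infty)$. In particular $\mu_*\ge0$.
\end{lem}

\begin{proof}
Fix $r_1\in(r_*,R_1)$. On a compact neighborhood $K$ of the graph of $Z_*$ over $[r_1,R_1]$, the right-hand side of the system is Lipschitz and $k\ge\kappa$ for some $\kappa>0$. Define
\[
T_n:=\D\cap\big\{r_1\le r\le R_1,\ u_n-1-2(r-r_1)/\kappa\le u\le u_n\big\}.
\]
Let $E_n(\rho)$ be the supremum of $|Z-Z_*|$ on $T_n\cap\{r\ge\rho\}$. By Lemma~\ref{compact}, $E_n(R_1)\to0$.

Suppose that $(r,Z)\in K$ on $T_n\cap\{r\ge\rho\}$. Both null rays through a point of this set, followed in the direction of increasing $r$, stay in $T_n$ until $r=R_1$. We integrate the equations for $\psi,\s,\mu$ along the outgoing ray and the equation for $\theta$ along the ingoing ray. Subtracting the equations for $Z_*$ gives
\[
E_n(\rho)\le CE_n(R_1)+C\int_\rho^{R_1}E_n(s)\,ds .
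\]
By Gronwall's inequality and continuity, $E_n(r_1)\to0$.

If $\lim r_0>r_1$, then $T_n$ contains the inner boundary over $[u_n-1,u_n]$. There $r_0'=-k/2\le-\kappa/2$, which is impossible for large $n$ because $r_0$ converges. Since $r_1>r_*$ is arbitrary, the lemma follows.
\end{proof}

\begin{lem}\label{nohair}
We have $\fy_*=0$, $\s_*=1$, $\mu_*=\mu_f$ and $r_*=r_f$.
\end{lem}

\begin{proof}
We omit the stars, except in $r_*$. The static equations give
\[
(r^3k\fy')'=\s r\nabla V,\qquad(r^2k)'=2r\s P .
\]
The function $J:=-r^3k\,\fy\cdot\fy'$ vanishes at infinity by Lemma~\ref{decay}. By Lemma~\ref{pot} it satisfies $J'\le-r^3k|\fy'|^2$. Suppose that $\fy\not\equiv0$. Then $J\ge j>0$ on some interval $(r_*,r_1]$.

On this interval let $\tau(r):=\int_r^{r_1}ds/(s^3k)$. Since $k\le N$ and $\mu\ge0$,
\[
\int|\fy_\tau|^2d\tau=\int_{r_*}^{r_1}r^3k|\fy'|^2dr\le\mu_f .
\]
Hence $|\fy|^2\lesssim1+\tau$. On the other hand $|\fy||\fy_\tau|\ge J\ge j$. So $\int d\tau/(1+\tau)<\infty$, and therefore $\tau$ and $\fy$ are bounded.

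As $k\le1$, the bound on $\tau$ implies $r_*>0$. The function $r^2k$ is Lipschitz on $(r_*,r_1]$ and $1/k$ is integrable there, so $k$ is bounded below. Then $\fy'$ is bounded, and $\s$ and $N\ge k$ are bounded below. The solution thus extends past $r_*$, which contradicts maximality. We conclude that $\fy\equiv0$. The other assertions follow from \eqref{bondi} and the values at infinity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exterior}]
By Lemmas~\ref{inward} and~\ref{nohair}, every sequence $u_n\to\infty$ has a subsequence along which $Z(u_n,\cdot)\to(0,0,1,\mu_f)$ locally uniformly on $(r_f,\infty)$. So this convergence holds as $u\to\infty$. Proposition~\ref{far} controls large $r$ uniformly.
\end{proof}

\subsection{Vanishing of the error near the horizon}

In this subsection $\mu_f>0$. We extend the definitions in Theorem~\ref{main} by letting $r_H(v)$ and $\mu_H(v)$ be the infima of $r$ and $\mu$ on $C_v$. Both are nondecreasing in $v$, and $\mu_H\le r_H^2$. By \eqref{ext}, $k$ is bounded below on $r\ge r_f+\de$ for large $u$, so every ingoing ray leaves this region. Thus
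\begin{equation}\label{penrose}
\mu_H(v)\le r_H(v)^2\le\mu_f .
\end{equation}
It remains to exclude a layer of mass that stays near $r=r_f$ and is never seen from outside.

\begin{prop}\label{horizon}
We have $\mu_H(v)\to\mu_f$ as $v\to\infty$.
\end{prop}

Fix $\eta>0$ such that $P\ge\frac12$ for $|\fy|\le\eta$. By \eqref{wave}, at points where
\begin{equation}\label{box}
r_f/2\le r\le2r_f,\qquad|\fy|\le\eta ,
\end{equation}
we have
\begin{equation}\label{thin}
(r^3)_{xy}\simeq\om,\qquad|\psi_{xy}|\lesssim\om|\fy| .
\end{equation}

\begin{lem}\label{corner}
There are $\de_0,c_0,C_0>0$ and a function $e(v)\to0$ with the following property. If $v$ is large and $p\in C_v$ satisfies $|r-r_f|\le\de_0$, $|\fy|\le\eta/2$ and $N\le c_0$, then at $p$ we have
\[
|\fy|\le C_0N^{1/4}+e(v),\qquad|r-r_f|\le C_0N^{1/2}+e(v).
\]
\end{lem}

\begin{proof}
Let $n:=N(p)$. Choose the null coordinates so that $p=(0,0)$, so that $\om=1$ on both positive half-axes, and so that $r_x(p)=r_y(p)=\sqrt{n/2}$. By \eqref{ray}, $r$ is increasing and concave on the half-axes. Along them $r$ reaches the values $v$ and $\infty$, respectively. So for large $v$ both have length at least $1$, and the square $[0,\ell]^2$ lies in $\D$ for $\ell\le1$. By \eqref{ray} again,
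\begin{equation}\label{edge}
r_x(x,0)\le\sqrt n,\qquad\int_0^1|\fy_x(x,0)|^2dx\lesssim\sqrt n .
\end{equation}
Here and below the same bounds hold with $x$ and $y$ exchanged.

Consider a subrectangle of $[0,\ell]^2$ with corner $p$ on which \eqref{box} holds and $|\log\om|\le1$. Let $\Phi$ be the supremum of $|\fy|$ on it. From \eqref{thin} and \eqref{edge} we obtain there
\begin{equation}\label{sq}
\begin{gathered}
r_x\lesssim\sqrt n+\ell,\qquad r-r(p)\lesssim\sqrt n+\ell^2,\\
|\psi-\psi(p)|\lesssim n^{1/4}+\ell^2\Phi,\qquad|\fy_x(x,y)|\lesssim|\fy_x(x,0)|+\Phi .
\end{gathered}
\end{equation}
Then \eqref{om} gives $|\log\om|\lesssim(n^{1/4}+\ell)^2$. If $\ell$, $c_0$ and $\de_0$ are small, these bounds improve the assumptions. By continuity they hold on the whole square. We fix $\ell$ small enough for this and for the absorption below.

At $p^+:=(\ell,\ell)$ we have $r^3(p^+)-r^3(p)\gtrsim\ell^2$ by \eqref{thin}. After decreasing $\de_0$, we thus have $r_f+\de_0\le r(p^+)\le2r_f$. By \eqref{late} and Proposition~\ref{exterior},
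\[
|\fy(p^+)|+|\mu(p^+)-\mu_f|\le e(v)
\]
for some function $e(v)\to0$ independent of $p$. Now \eqref{sq} gives $\Phi\lesssim e(v)+n^{1/4}+\ell^2\Phi$, and so $\Phi\lesssim e(v)+n^{1/4}$. Next we integrate \eqref{mass} along two sides of the square, using \eqref{edge} and \eqref{sq}. This gives
\[
0\le\mu(p^+)-\mu(p)\lesssim\sqrt n+\Phi^2 .
\]
Since $\mu(p)=r(p)^2(1-n)$, the lemma follows after multiplying $e$ by a constant.
\end{proof}

For small $c>0$, call a point \emph{$c$-tame} if it satisfies
\[
N\le c,\qquad|\fy|\le(C_0+1)c^{1/4},\qquad|r-r_f|\le(C_0+1)c^{1/2}.
\]
Choose $v_c$ so large that Lemma~\ref{corner} applies, with $e(v)\le\sqrt c$, for $v\ge v_c$. Then by continuity:
\begin{equation}\label{persist}
\begin{gathered}
\text{a curve in $\{v\ge v_c\}$ that starts at a $c$-tame point}\\
\text{remains $c$-tame for as long as $N\le c$ on it.}
\end{gathered}
\end{equation}
The next lemma shows that $N$ cannot return from a very small value to $c$ along both null directions that point inward.

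\begin{lem}\label{shell}
For every sufficiently small $c>0$ there is $n_c>0$ with the following property. If the segments $\{x_1\}\times[y_0,y_1]$ and $[x_0,x_1]\times\{y_1\}$ consist of $c$-tame points and $N(x_1,y_0)=N(x_0,y_1)=c$, then $N(x_1,y_1)\ge n_c$.
\end{lem}

\begin{proof}
Constants in this proof are independent of $c$. Let $n:=N(x_1,y_1)$. We may assume that $n\le c/100$.

We claim that $[x_0,x_1]\times[y_0,y_1]$ lies in $\D$ and that \eqref{box} holds on it. Suppose this is true for $[x,x_1]\times[y_0,y_1]$. We integrate \eqref{thin} from the two given segments. Since $r$ is monotone in both variables, the first relation gives $\iint\om\lesssim\sqrt c$ and $|r-r_f|\lesssim\sqrt c$. The second then gives $|\fy|\lesssim c^{1/4}$. For small $c$ the claim follows by continuity in $x$.

By \eqref{thin}, $r^2r_y$ increases in $x$, and $\int|\psi_{xy}|\,dx\lesssim r_y(x_1,y)$. The same holds with the variables exchanged. So on the rectangle we have
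\begin{gather}
r_y(x,y)\lesssim r_y(x_1,y),\qquad|\fy_y(x_1,y)|\lesssim|\fy_y(x,y)|+r_y(x_1,y),\label{cmp1}\\
|\fy_x(x,y_1)|\lesssim|\fy_x(x,y_0)|+r_x(x,y_1).\label{cmp2}
\end{gather}

Set $I(x):=\int_{y_0}^{y_1}r|\fy_y|^2r_y^{-1}\,dy$. By \eqref{mass} and $P\ge0$ we have $(\log r^2N)_y\ge-r|\fy_y|^2/r_y$. Therefore $I(x_1)\ge\log(c/n)-C$. By \eqref{cmp1}, $I(x)\ge C^{-1}I(x_1)-C$ for all $x\in[x_0,x_1]$. The function $\beta:=r_y/\om$ satisfies $\beta(x,y_1)=e^{-I(x)}\beta(x,y_0)$ by \eqref{ray}. Hence
\begin{equation}\label{beta}
\beta(x,y_1)\le C(n/c)^{1/C}\beta(x,y_0).
\end{equation}

By \eqref{mass}, $(r^2N)_x=2rPr_x-2r^3\beta|\fy_x|^2$. We integrate this along $y=y_1$ and use \eqref{cmp2}, \eqref{beta} and $\beta r_x=N/2$:
\begin{align*}
c&\lesssim\int_{x_0}^{x_1}\beta|\fy_x|^2(x,y_1)\,dx\\
&\lesssim\Big(\frac nc\Big)^{1/C}\int_{x_0}^{x_1}\beta|\fy_x|^2(x,y_0)\,dx+\int_{x_0}^{x_1}Nr_x(x,y_1)\,dx\lesssim\Big(\frac nc\Big)^{1/C}M+c^{3/2}.
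\end{align*}
For small $c$ the last term can be absorbed, and we obtain a lower bound for $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{horizon}]
Fix a small $c$. By \eqref{penrose}, the label $v$ tends to infinity along each curve $r=r_f+\de$. By Proposition~\ref{exterior} and a diagonal argument, there are points $p_j$, with coordinates $u_j,v_j\to\infty$, at which $r\to r_f$, $N\to0$ and $\fy\to0$. For large $j$ they are $c$-tame and satisfy $N<n_c$.

From $p_j$ we follow the ingoing ray to the future, and we follow the outgoing ray to the past as far as $v=v_c$. By \eqref{persist} each ray remains $c$-tame until $N$ reaches $c$. In particular it does not reach the center before then. By Lemma~\ref{shell}, $N$ cannot reach $c$ on both rays. At a $c$-tame point we have $\mu=r^2(1-N)\ge\mu_f-C\sqrt c$.

If the ingoing ray remains $c$-tame for some $j$, then $\mu_H(v_j)\ge\mu_f-C\sqrt c$. Otherwise, for all large $j$, the point of $C_{v_c}$ with $u=u_j$ is $c$-tame. Since $\mu$ decreases along $C_{v_c}$, this gives $\mu_H(v_c)\ge\mu_f-C\sqrt c$. Now $\mu_H$ is nondecreasing and $c$ is arbitrary, so \eqref{penrose} completes the proof.
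\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Corollary~\ref{rad} gives \eqref{balance}, and Proposition~\ref{exterior} gives \eqref{ext}.

Suppose that $\mu_f>0$. By Proposition~\ref{horizon} and \eqref{penrose}, $\mu_H\to\mu_f$ and $r_H\to r_f$. In particular $C_v$ exists for all $u$ when $v$ is large. Fix a small $c$. If $\de$ is small and $v$ is large, then
\[
N\le1-\mu_H(v)/(r_f+\de)^2\le c\quad\text{on }C_v\cap\{r\le r_f+\de\}.
\]
By \eqref{ext}, \eqref{tight} and \eqref{late}, $\fy$ tends to zero uniformly on $C_v\cap\{r\ge r_f+\de\}$ as $v\to\infty$. So the point of $C_v$ with $r=r_f+\de$ is $c$-tame for large $v$. By \eqref{persist}, so is the rest of the ray. Hence $\limsup_{v\to\infty}\sup_{C_v}|\fy|\lesssim c^{1/4}$, and \eqref{hor} follows.

It remains to prove \eqref{dec}. We have $\mu_H(v)\to\mu_f$ in both cases, because $0\le\mu_H\le\mu_f$ handles the case $\mu_f=0$. By \eqref{muu} and \eqref{balance},
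\[
\int_{C_v}\big(\s^{-1}r^3|\Lb\fy|^2+2rkV\big)\,du=2\big(\mu(0,v)-\mu_H(v)\big)\to\int_0^\infty|F|^2\,du .
\]
By \eqref{psiu} and \eqref{late}, the restriction of $\s^{-1/2}r^{3/2}\Lb\fy$ to $C_v$ converges to $F$ uniformly on bounded intervals of $u$. It therefore converges weakly in $L^2(0,\infty)$. Since $V\ge0$, the last display forces the convergence to be strong and the potential term to tend to zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{trapped}]
Take an orbit far out on the initial surface, and consider the part of the exterior that lies in its causal future. The inner boundary is an ingoing ray that ends on the event horizon, and $\fy=0$ on the initial outgoing cone. The exterior contains no trapped or anti-trapped orbits. By \eqref{mass}, $\mu$ increases outward along the untrapped part of the initial surface, starting from a positive value at the outermost marginally trapped orbit. It also increases along outgoing rays, so $\mu>0$ in the exterior.

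The limit of $\s$ at infinity is approached uniformly in $u$, as in the proof of Proposition~\ref{far}, so $u$ can be normalized as in (H2). By \cite{DH} and Remark~\ref{compl}, we have an outer region with complete null infinity and $r_f>0$. Theorem~\ref{main} applies, and $r_H(v)$ is the radius of the event horizon.
\end{proof}

\end{document}
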